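\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}

\title{Measure equivalence rigidity of finitely presented simple Kac-Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
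We determine the measure equivalence class of every 2-spherical Kac-Moody lattice of hyperbolic type. Up to finite kernels, it consists of the lattices in the automorphism group of the product of its two buildings. Two such groups are measure equivalent only if their buildings are isomorphic. We also show that every irreducible non-affine 2-spherical type gives infinitely many measure equivalence classes of finitely presented, Kazhdan, simple groups.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 20E32, 20E42, 20G44, 22E40, 37A20.

\vspace*{2mm}\noindent Keywords and Phrases: Infinite simple groups, Kac-Moody groups, measure equivalence, hyperbolic buildings, rigidity.
\end{abstract}

\section{Introduction}

Kac-Moody groups over finite fields are among the few known sources of infinite finitely presented simple groups with property $(T)$ \cite{AM,CR,DJ}. Other sources have appeared recently: lattices of Euclidean buildings \cite{LW} and Brin-Thompson groups \cite{SS}. We study the classification of the Kac-Moody examples up to measure equivalence.

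L\'opez Neumann \cite{LN} proved that they meet infinitely many classes. He takes well-chosen Weyl groups of growing rank, and separates the lattices by their $\ell^2$-Betti numbers using Gaboriau's theorem \cite{Ga}. Uncountable families of pairwise inequivalent Kazhdan groups have since been constructed \cite{ITD,FS}. Those of \cite{FS} are simple, but not finitely presented.

We describe the entire class of a Kac-Moody lattice of hyperbolic type. We say that a Coxeter system is \emph{of hyperbolic type} if it is generated by the reflections in the facets of a polytope $\Delta\subset\mathbb H^n$ which is either compact with $n\ge2$, or a simplex of finite volume with $n\ge3$. This covers all 2-spherical generalized Cartan matrices that are hyperbolic in the usual sense, for instance $E_{10}$.

\begin{thm}\label{main}
Let $\Lambda$ be a Kac-Moody lattice over $\mathbb F_q$ whose Weyl group is of hyperbolic type, and let $X$ be its building.
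\begin{enumerate}
\item A countable group is measure equivalent to $\Lambda$ if and only if its quotient by some finite normal subgroup is isomorphic to a lattice in $\Aut(X\times X)$.
\item If $\Lambda'$ is another such lattice, with building $X'$, then $\Lambda$ and $\Lambda'$ are measure equivalent if and only if $X$ and $X'$ are isomorphic. In particular, the measure equivalence class determines $q$ and the Coxeter system.
\end{enumerate}
\end{thm}

The only condition on $q$ is the one that makes $\Lambda$ a lattice, and no integrability is assumed of the couplings. For an example, take the generalized Cartan matrix
\[
\begin{pmatrix}2&-1&-1\\-1&2&-2\\-1&-1&2\end{pmatrix},
\]
whose Weyl group is the $(3,3,4)$ triangle group. For large $q$ the groups are finitely presented, Kazhdan and simple. They are pairwise not measure equivalent, although their sequences of $\ell^2$-Betti numbers are all proportional: by \cite[Section 8]{DJ}, only the one in degree $4$ is non-zero.

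Our second result removes the choice of the Weyl group from the theorem of \cite{LN}.

\begin{thm}\label{general}
Let $\Lambda$ be a Kac-Moody lattice and let $r\ge 2$. There is $q_0$ such that no Kac-Moody lattice with 2-spherical Weyl group of rank at most $r$, over a field with at least $q_0$ elements, is measure equivalent to $\Lambda$.

Consequently, for every generalized Cartan matrix with infinite, irreducible, non-affine, 2-spherical Weyl group, the corresponding finitely presented, Kazhdan, simple groups meet infinitely many measure equivalence classes, and each class contains finitely many of them.
\end{thm}

We do not know whether Theorem \ref{main} holds for all these Weyl groups.

The proof of Theorem \ref{main} compares volumes, as in the proofs of Mostow rigidity by Gromov and Thurston and by Besson, Courtois and Gallot \cite{BCG}. A coupling pulls back each chamber of $X'$ to a finitely supported integral cochain on $X$. We define a norm on such cochains by averaging over apartments. A Milnor-Wood inequality bounds the mean norm of the pulled back chambers from above. In the other direction, $\ell^2$-homology shows that they are non-trivial, and we prove that a non-trivial cochain has norm at least $1$, with equality only for a single chamber. The two bounds match, so chambers go to chambers.

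The closest earlier work is that of Bader, Furman and Sauer \cite{BFS}, who use volume to prove rigidity of $\mathrm{Isom}(\mathbb H^n)$ for \emph{integrable} couplings. Here $\ell^2$-homology in top degree takes the place of integrability. Mostow and quasi-isometric rigidity of Fuchsian buildings are due to Bourdon, Bourdon-Pajot and Xie, see \cite{Bo,Xie}. We use Furman's method \cite{Fu} to pass from self-couplings to arbitrary groups, and our treatment of products follows ideas of Adams \cite{Ad} and Monod-Shalom \cite{MS}. Theorem \ref{general} combines the non-linear Garland method of Wang and Izeki-Nayatani \cite{Wa,IN} with a correction procedure in the spirit of \cite{EK}.

Section 2 contains the background. Section 3 studies the norm on cochains. Section 4 deals with cusps and products. Section 5 proves the volume inequality and Theorem \ref{main}. Section 6 proves Theorem \ref{general} and relies only on Section 2.

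\section{Kac-Moody groups and their couplings}

\subsection{Kac-Moody groups}

We refer to \cite{AB} for buildings and to \cite{Re} for Kac-Moody groups. Fix a generalized Cartan matrix with infinite Weyl group $(W,S)$. Let $\Lambda$ be the subgroup of the split Kac-Moody group over $\mathbb F_q$ generated by the root groups, divided by its center. It acts on two isomorphic buildings of thickness $q+1$, both denoted by $X$. Its closure $G$ in $\Aut(X)$ is generated by compact subgroups, hence is unimodular. Put $W(t)=\sum_{w\in W}t^{\ell(w)}$.

\begin{thm}[\cite{AM,CR,DJ}]\label{KM}
If $W(1/q)<\infty$, then $\Lambda$ is a lattice in $G\times G$. If moreover $W$ is irreducible, non-affine and 2-spherical, and $q$ is large, then $\Lambda$ is finitely presented, Kazhdan and simple.
\end{thm}

We call $\Lambda$ a \emph{Kac-Moody lattice} when $W(1/q)<\infty$, and we assume this throughout. We write $\Ch X$ for the set of chambers, $w(c,e)$ for the Weyl distance and $\ell(c,e)$ for its length. Panels and apartments are viewed as sets of chambers, and we use the complete system of apartments. Isomorphisms of buildings may permute types.

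\begin{lem}\label{exchange}
Let $A$ be an apartment.
\begin{enumerate}
\item Let $P$ be a panel meeting $A$, let $H_0,H_1$ be the two roots of $A$ it determines, and let $e\in P\setminus A$. There is a root $H_2\ni e$ such that $H_0\cup H_2$ and $H_1\cup H_2$ are apartments. We say that they are obtained by an \emph{exchange} at $P$.
\item Let $A'$ be an apartment and $c\in A\cap A'$. Finitely many exchanges, each keeping the root containing $c$, make $A$ agree with $A'$ on any given ball around $c$.
\item The stabilizer $G_c$ is transitive on the apartments containing $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $A$ is a $\Lambda$-translate of the standard apartment. Then 1 is the Moufang property, and the exchange keeping $H_i$ is realized by the root group $U_{H_i}$. For 2, let $e\in A'\setminus A$ be closest to $c$. Let $x$ precede it on a minimal gallery from $c$, and let $P$ be their common panel. Every chamber of $A\cap A'$ projects to $x$ on $P$, so $A\cap A'$ lies in the root of $A$ containing $x$. An exchange at $P$ therefore adds $e$ to $A\cap A'$, and we iterate. Compactness of $G_c$ now gives 3, and with it 1 and 2 for all $A$.
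\end{proof}

\subsection{Hyperbolic buildings}

Let $W$ be of hyperbolic type. If $n=2$ we choose $\Delta$ with an inscribed circle. Then isomorphisms of Coxeter systems are induced by isometries of polytopes. Taking every chamber to be a copy of $\Delta$ makes $X$ a proper CAT$(-1)$ space whose apartments are copies of $\mathbb H^n$ \cite{Da,GP}. We call $X$ a \emph{hyperbolic building}, and write $\overline X=X\cup\partial X$.

The ideal vertices of the chambers are points of $\partial X$, called \emph{cusps}. They correspond to the residues of irreducible affine type and rank $n$. There is an invariant family of disjoint horoballs at the cusps, on whose complement $G$ acts cocompactly. Adding the cusps to $X$ gives a contractible cell complex $\widehat X$, in which all other cells have compact stabilizers. We identify each cell with a face of $\Delta$ and orient the cells so that the boundary of a chamber is the sum of its panels.

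\begin{lem}\label{panels}
A bijection between the chambers of two hyperbolic buildings which induces a bijection on panels is an isomorphism.
\end{lem}

\begin{proof}
It preserves gallery distances, and at each chamber $c$ it induces a bijection $\sigma_c:S\to S'$. We have $m_{st}<\infty$ if and only if, for some chamber $e$, both the $s$-panel and the $t$-panel of $c$ contain a chamber closer to $e$ than $c$. The nearest such $e$ are at distance $m_{st}$, and are joined to $c$ by galleries of alternating type. So $\sigma_c$ is an isomorphism of Coxeter systems. Following these galleries, we see that if $c_1$ is $s$-adjacent to $c$, then $\sigma_{c_1}$ and $\sigma_c$ agree on all $t$ with $m_{st}<\infty$. An isometry of $\Delta$ preserving a facet and each adjacent facet is trivial. Hence $\sigma_c$ is independent of $c$.
\end{proof}

We have $\Aut(X\times X)=\Aut(X)^2\rtimes\mathbb Z/2$.

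\begin{lem}\label{icc}
The Dirac mass at $1$ is the only probability measure on $\Aut(X)$ invariant under conjugation by $G$. The same holds for $\Aut(X\times X)$ and $G\times G$.
\end{lem}

\begin{proof}
For such a measure, the law of $d(\gamma x,x)$ is the same for all $x$ in an orbit. An automorphism fixing $\partial X$ preserves every apartment, so it is trivial by thickness. If the measure is not the Dirac mass, then some $\xi$ in a countable dense subset of $\partial X$ is moved with positive probability. Taking $x_j\to\xi$ in an orbit, we get $d(\gamma x_j,x_j)\to\infty$ with positive probability, a contradiction. In the product, the points $(x_j,x_0)$ show in the same way that almost no $\gamma$ swaps the factors, and we project to each factor.
\end{proof}

\subsection{Couplings and mass transport}

Let $(X,G)$ and $(X',G')$ be as in Section 2.1, or products of two such pairs. Fix chambers $o$ and $o'$. A \emph{measure equivalence coupling} is a measure space $\Omega$ with commuting measure preserving actions of $G$ and $G'$, which is equivariantly isomorphic both to $G\times Y$ and to $G'\times Y'$ for some finite measure spaces $Y,Y'$ \cite{BFS}. It can be taken ergodic, and a lattice is measure equivalent to its ambient group. We need a weaker notion.

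\begin{defn}
A \emph{coupling} of $X$ and $X'$ is a non-zero standard $\sigma$-finite measure space $(\Omega,m)$, with commuting measure preserving actions of $G$ and $G'$, that admits a $G$-equivariant map $a:\Omega\to\Prob(\Ch X)$ with $\int a(\omega)(o)\,dm<\infty$, and a similar $G'$-equivariant map $a'$.
\end{defn}

For a $G'$-invariant function $h\ge0$ put $\int_{\Omega/G'}h=\int h(\omega)a'(\omega)(o')\,dm$. Unimodularity gives $\sum_{c'}M(o',c')=\sum_{c'}M(c',o')$ for every invariant kernel $M\ge0$. Hence, for $G'$-invariant $\Psi\ge0$,
\begin{equation}\label{unfold}
\int_{\Omega/G'}\sum_{c'}\Psi(\omega,c')=\int_\Omega\Psi(\omega,o')\,dm .
\end{equation}
In particular the finite measure on $\Omega/G'$ does not depend on $a'$, and is $G$-invariant.

An object is called \emph{random} if it depends measurably and $G\times G'$-equivariantly on $\omega$. For a random function $h$ on $\Ch X$ put $\E h=\int_{\Omega/G'}h(\omega,o)$, and define $\E'$ symmetrically. For random $\Psi\ge0$, \eqref{unfold} and unimodularity give the \emph{mass transport} identities
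\[
\E\sum_{c'}\Psi(c,c')=\E'\sum_{c}\Psi(c,c'),\qquad \E\sum_e\Psi(c,e)=\E\sum_e\Psi(e,c).
\]

Multiplying $\Omega$ by a free probability measure preserving action of $G\times G'$ \cite{AEG} gives a coupling on which the action is essentially free. We call it a \emph{free} coupling. The action on pairs $(\omega,\sigma)$, where $\sigma$ is a cell with compact stabilizer, is then free and has a measurable transversal. By measurable selection, any cell by cell construction that is possible for almost every $\omega$ can be made random.

A \emph{section} of a $G'$-space is a $G'$-equivariant measurable map to it, defined on $\Omega$ or on an invariant subset. The group $G$ acts on sections. We shall use the following observation.
\begin{equation}\label{compact}
\text{A closed subgroup of $G$ fixing a section $M$ of $\Prob(\Ch X')$ is compact.}
\end{equation}
Indeed, it preserves the finite measure $M(\omega)(o')\,dm$, hence also its image on $\Ch X$ under $a$.

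The last result we recall is Furman's method, in the form given in \cite[Section 2 and Appendix A]{BFS}.

\begin{thm}\label{furman}
Let $H$ be a closed unimodular subgroup of a locally compact second countable group $\mathcal G$. Suppose that the Dirac mass at $1$ is the only probability measure on $\mathcal G$ invariant under conjugation by $H$. Suppose also that every ergodic measure equivalence self-coupling of $H$ has an $H\times H$-equivariant measurable map to $\mathcal G$. Then every countable group $\Gamma$ measure equivalent to $H$ has a homomorphism $\rho:\Gamma\to\mathcal G$, with finite kernel and discrete image, such that $\mathcal G/\rho(\Gamma)$ carries an $H$-invariant probability measure.
\end{thm}

\section{Cochains and apartments}

\subsection{Cycles}

A \emph{cycle} is a function on $\Ch X$ whose sum over each panel is zero. Every apartment $A$ has two \emph{orientations}: these are the cycles equal to $\pm1$ on $A$ and to $0$ elsewhere. We denote an orientation by $A$ as well. Every cycle $z$ satisfies
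\begin{equation}\label{sphere}
\sum_{e:\,w(c,e)=w}z(e)=(-1)^{\ell(w)}z(c),
\end{equation}
because the chambers $e$ with $w(c,e)\in\{w,ws\}$ form a union of panels. The function $k_c(e)=(-1/q)^{\ell(c,e)}$ is an $\ell^2$-cycle, and \eqref{sphere} gives $\langle z,k_c\rangle=W(1/q)z(c)$. So the orthogonal projection $\Pi$ of $\ell^2(\Ch X)$ onto the cycles is given by
\[
\Pi c=k_c/W(1/q).
\]
In particular $\Pi c\neq0$, and $\Pi c\ne\pm\Pi e$ for $c\neq e$.

\begin{lem}\label{relations}
Let $E$ be a finite non-empty set of chambers such that $\sum_{e\in E}\pm\Pi e=0$ for some choice of signs. Then $|E|\ge q+1$, and equality implies that $E$ is a panel.
\end{lem}

\begin{proof}
Evaluating at $c\in E$ gives $\sum_{e\in E\setminus\{c\}}q^{-\ell(c,e)}\ge1$. So $|E|\geq q+1$, and in case of equality the chambers of $E$ are pairwise adjacent.
\end{proof}

The apartments containing $c$ carry a unique $G_c$-invariant probability measure. It gives mass $q^{-\ell(c,e)}$ to those that also contain $e$, and $G_c\cap G_e$ is transitive on these. So the measures patch to a $G$-invariant measure $\mu$ of full support on the space of all apartments, with
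\[
\mu\{A:c,e\in A\}=q^{-\ell(c,e)} .
\]
For a finitely supported function $\alpha:\Ch X\to\mathbb Z$ we define
\[
N(\alpha)=\int|\langle A,\alpha\rangle|\,d\mu(A).
\]
Expanding the square gives $\int\langle A,\alpha\rangle^2d\mu=W(1/q)\|\Pi\alpha\|^2$. Thus $\Pi\alpha=0$ if and only if $\alpha$ pairs to zero with all apartments.

For oriented apartments $A,A'$, put $\varphi(A,A')=A(e)A'(e)$ if they have a common chamber $e$, and $\varphi(A,A')=0$ otherwise. This is well defined because $A\cap A'$ is convex.

\begin{lem}\label{reproducing}
For every oriented apartment $A$ and every chamber $c$,
\[
A(c)=\int\varphi(A,A')A'(c)\,d\mu(A').
\]
\end{lem}

\begin{proof}
This is clear if $c\in A$, so let $c\notin A$. As $\sum_{e\in A}q^{-\ell(c,e)}<\infty$, the set $A\cap A'$ is finite for almost every $A'\ni c$, and the sums below converge absolutely.

For a finite non-empty convex set $C\subset A$ we have $\sum_{R\subset C}(-1)^{\operatorname{rk}R}=1$, where $R$ runs over the spherical residues of $A$. To see this, fix $e_0\in C$ and group the $R$ by their chamber $e$ farthest from $e_0$. Those with a given $e$ correspond to the subsets of the descent set of $w(e_0,e)$, so they cancel unless $e=e_0$.

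Insert this identity in the integral, with $C=A\cap A'$. Let $R$ have type $T$, and let $e$ be the projection of $c$ on the residue of $X$ containing $R$. No apartment contains $R\cup\{c\}$ unless $e\in R$. If $e\in R$, such apartments have measure $q^{-\ell(c,e)-\ell(w_T)}$, where $w_T$ is the longest element of $\langle T\rangle$, and on them the integrand equals $(-1)^{\ell(c,e)}A(e)$. The integral is therefore
\[
\sum_{w\in W}(-1/q)^{\ell(w)}\Big(\sum_T(-1)^{|T|}q^{-\ell(w_T)}\Big)\sum_{e:\,w(c,e)=w}A(e),
\]
where $T$ runs over the spherical subsets of $\{s:\ell(ws)>\ell(w)\}$. The last sum vanishes by \eqref{sphere}.
\end{proof}

\subsection{Cochains of minimal norm}

\begin{prop}\label{minimal}
Let $\alpha:\Ch X\to\mathbb Z$ be finitely supported, with $\Pi\alpha\ne0$. Then $N(\alpha)\ge1$. If $N(\alpha)=1$, then $\Pi\alpha=\pm\Pi c$ for a unique chamber $c$.
\end{prop}

\begin{proof}
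Let $\cA$ be the non-empty open set of apartments that pair non-trivially with $\alpha$. Orient them so that the pairing is positive. For $A\in\cA$, Lemma \ref{reproducing} gives
\[
1\le\langle A,\alpha\rangle=\int_{\cA}\varphi(A,A')\langle A',\alpha\rangle\,d\mu(A')\le N(\alpha).
\]
Suppose $N(\alpha)=1$. Then all these pairings equal $1$, we have $\mu(\cA)=1$, and
\begin{equation}\label{meet}
\text{for every $A\in\cA$, almost every $A'\in\cA$ satisfies $\varphi(A,A')=1$.}
\end{equation}

\emph{Step 1.} Let $P$ be a panel met by some $A\in\cA$. Each member of $\cA$ meeting $P$ gives an ordered pair in $P$, formed by its positive and its negative chamber. Each pair that occurs does so on an open set. By \eqref{meet}, any two of these pairs agree in one coordinate. Indeed, apartments meeting $P$ in disjoint pairs have no common chamber, as one sees by projecting to $P$. So all the pairs have one coordinate in common.

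An exchange at $P$ writes the cycle $A$ as the sum of two oriented apartments. Their pairings with $\alpha$ lie in $\{0,\pm1\}$ and add up to $1$, so exactly one of them is in $\cA$. Hence at least two pairs occur, and a unique chamber $s(P)\in P$ lies in all members of $\cA$ meeting $P$. It follows that \emph{an exchange at $P$ keeping the root containing $s(P)$ preserves $\cA$, together with the orientation on that root.}

\emph{Step 2.} The quantity $\mu\{A\in\cA:c\in A\}$ tends to $0$ as $c\to\infty$. Choose $c$ maximizing it. Then $s(P)=c$ for every panel $P$ of $c$, since otherwise $s(P)$ would have a larger value.

Let $A\in\cA$ contain $c$, and let $P$ be any panel meeting $A$, with roots $H_0\ni c$ and $H_1$. We claim that $s(P)\in H_0$. If not, an exchange at $P$ gives $A_1=H_1\cup H_2\in\cA$, and $c\notin A_1$. The wall of $P$ does not bound $c$, since otherwise $A_1$ would meet a panel of $c$ without containing $c$. So $c$ has the same neighbours in $A$ and in $H_0\cup H_2$. These two apartments cover $A_1$. Hence every chamber of $A_1$ is joined to $c$ by a minimal gallery passing through a neighbour of $c$ in $A$.

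On the other hand, exchanges at the panels of $c$ produce a member of $\cA$ containing $c$ and none of these neighbours. This is an open condition, and by convexity an apartment satisfying it is disjoint from $A_1$. This contradicts \eqref{meet} and proves the claim.

\emph{Step 3.} Thus every exchange keeping the root containing $c$ preserves $\cA$ and the sign at $c$. By Lemma \ref{exchange}, all apartments containing $c$ belong to $\cA$, with the same sign $\varepsilon$ at $c$. They have measure $1=\mu(\cA)$. Therefore $N(\alpha-\varepsilon c)=0$.
\end{proof}

\section{Cusps and products}

\subsection{Commuting subgroups}

Let $\Omega$ be a coupling of $(Y,\GG)$ and $(Y',\GG')$, where $Y$ and $Y'$ are hyperbolic buildings or products of two. Let $X'$ be a factor of $Y'$. Assume that $\GG'$ acts freely, so that $\Ch X'$ has a section $u$. We identify a chamber with a fixed interior point.

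Let $L<\GG$ be closed. On an invariant subset of $\Omega$, we say that $L$ is \emph{elliptic} for $X'$ if it fixes a section of $\Prob(\Ch X')$. We say that it is \emph{small} for $X'$ if there are sections $M_k$ of $\Prob(\Ch X')$ with $\|gM_k-M_k\|_1\to0$ almost everywhere, for each $g\in L$. Two remarks will be used.

(i) If $L$ is small for all factors of $Y'$ on a set of positive measure, then $L$ preserves a mean on $\Ch Y$. Indeed, take the product $M_k$ of the sections. By \eqref{unfold} the functions $M_k(\omega)(o')$ have constant norm in $L^1(\Omega)$ and are asymptotically invariant. We push them to $\Ch Y$ by $a$.

(ii) If $L$ fixes two almost everywhere distinct sections of the set of cusps, then it is elliptic. Indeed, it fixes the midpoint between the two horoballs, and hence the uniform measure on the chambers containing that point.

\begin{lem}\label{trichotomy}
Let $L_1,L_2<\GG$ be commuting closed subgroups. There is a partition $\Omega=\Omega_1\sqcup\Omega_2\sqcup\Omega_3$, invariant under $\GG'$ and under the normalizer of $L_2$, such that:
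\begin{enumerate}
\item $L_1$ is elliptic on $\Omega_1$;
\item $L_2$ is small on $\Omega_2$;
\item on $\Omega_3$, the group $L_2$ fixes a unique section of the probability measures on the cusps of $X'$, and this section consists of Dirac masses.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega_2$ be the largest invariant set, up to null sets, on which $L_2$ fixes a section $\nu$ of $\Prob(\overline{X'})$ giving no mass to cusps. Let $\Omega_3$ be the largest invariant subset of the complement on which $L_2$ fixes a section $\eta$ of measures on the cusps. Let $\Omega_1$ be the rest.

The midpoint map of (ii) sends the off-diagonal part of $\eta\otimes\eta$ to an invariant measure on $X'$. So that part is zero on $\Omega_3$, and $\eta$ is a Dirac mass. Averaging two sections gives uniqueness. This proves 3.

For 2, choose an equivariant family of compactly supported Lipschitz functions $\chi_c\ge0$, $c\in\Ch X'$, whose sum is at least $1$ outside the horoballs. A ray from $x$ to a boundary point $\xi$ which is not a cusp spends infinite time outside the horoballs. Integrate the $\chi_c$ along this ray until the total mass is $k$, and divide by $k$. This gives $m_k(\xi,x)\in\Prob(\Ch X')$. Asymptotic rays converge exponentially, so $\|m_k(\xi,x)-m_k(\xi,y)\|_1\to0$. For $\xi\in X'$, let $m_k(\xi,x)$ be uniform on the chambers containing $\xi$. Then $M_k=\int m_k(\xi,u)\,d\nu(\xi)$ is as required.

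For 1, we work on $\Omega_1$. Let $g_k\in L_1$, and let $\nu$ be a weak-$*$ limit of the Dirac masses at $g_ku$. For $h\in L_2$, the law of $d(hg_ku,g_ku)$ on $\Omega_1/\GG'$ does not depend on $k$. Sequences at bounded distance have the same limits in $\partial X'$. So the restriction of $\nu$ to $\partial X'$ is $L_2$-invariant, and hence zero. It follows that the functions $d(gu,u)$, $g\in L_1$, are bounded in measure.

Consider the Hilbert space of square integrable sections of $\ell^2(\Ch X')$. The closed convex hull of the orbit $L_1u$ does not contain $0$, as one sees by pairing with the indicator function of a large ball around $u$. Its element $\zeta$ of least norm is $L_1$-invariant. The section $\zeta^2/\|\zeta\|_2^2$ shows that $L_1$ is elliptic on a set of positive measure. The same argument applies on every $L_1L_2$-invariant subset of $\Omega_1$. The largest set on which $L_1$ is elliptic is $L_2$-invariant, so it contains $\Omega_1$.
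\end{proof}

\subsection{Cusps}

\begin{prop}\label{cusps}
A free coupling of hyperbolic buildings $X$ and $X'$ admits a random bijection $\kappa$ from the cusps of $X$ to the cusps of $X'$.
\end{prop}

\begin{proof}
Let $\xi$ be a cusp of the standard chamber and $R$ its residue, an affine building of dimension $n-1\ge2$. For each class $i$ of parallel walls in the standard apartment of $R$, let $L_i$ be the closed subgroup generated by the root groups of these walls. It preserves the parallel set of these walls in $R$, which is the product of a Euclidean space and a thick tree. It acts on the tree with each vertex stabilizer transitive on the incident edges, so it preserves no probability measure on the compactified tree. Projecting $X$ to $R$ and then to the tree, we see that $L_i$ preserves no mean on $\Ch X$.

Let $T<\Lambda$ be the preimage of the translation subgroup of the Weyl group of $R$. It is non-compact and normalizes every $L_i$. Some $t\in T$ is a non-trivial translation parallel to the walls of class $i$. It normalizes each of their root groups, which have order $q$, so we may replace it by a power that centralizes $L_i$.

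Apply Lemma \ref{trichotomy} to $\langle t\rangle$ and $L_i$. The set $\Omega_1$ is null by \eqref{compact}, and $\Omega_2$ is null by (i). So $L_i$ fixes a unique section $\eta_i$ of the cusps of $X'$. By uniqueness $T$ fixes every $\eta_i$. By (ii) and \eqref{compact}, the $\eta_i$ are all equal to one section $\eta$.

The kernel $K$ of the action of $G_\xi$ on $R$ is compact and normal. Averaging over $K$ and using uniqueness again, we see that $K$ fixes $\eta$. By the Levi decomposition \cite{Re}, the groups $K$, $T$ and $L_i$ generate a dense subgroup of $G_\xi$. So $G_\xi$ fixes $\eta$, and we can set $\kappa_\omega(g\xi)=(g\eta)(\omega)$. Do this for each cusp of the standard chamber, and define $\kappa'$ symmetrically.

The law of $\kappa'\kappa(\xi)$ on $\Omega/G'$ is a finite $G_\xi$-invariant measure on the cusps of $X$. The stabilizer of two distinct cusps is compact, so $G_\xi$ has no finite orbit other than $\{\xi\}$. Thus $\kappa'\kappa=\mathrm{id}$, and likewise $\kappa\kappa'=\mathrm{id}$.
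\end{proof}

\subsection{Products}

\begin{prop}\label{products}
Let $X_1,X_2,X_1',X_2'$ be hyperbolic buildings, and let $\Omega$ be an ergodic measure equivalence coupling of $\GG=G_1\times G_2$ and $\GG'=G_1'\times G_2'$. After renumbering the primed factors, there are couplings $\Omega^{(i)}$ of $X_i$ and $X_i'$, and non-singular equivariant maps $\Omega\to\Omega^{(i)}$, for $i=1,2$.
\end{prop}

\begin{proof}
Apply Lemma \ref{trichotomy} to $G_1$ and $G_2$, in either order, with target $X_j'$. By ergodicity one of the three sets is conull. It is not $\Omega_3$: the section of cusps would be $\GG$-invariant, and would give a finite $\GG'$-invariant measure on the cusps.

The group $G_i$ preserves no probability measure on $\overline{X_i}$, and so no mean on $\Ch X_i$. By (i), $G_2$ fails to be small for some target, say $X_1'$ after renumbering for the moment. Then $G_1$ is elliptic, and thus small, for $X_1'$. So $G_1$ is not small for $X_2'$, and $G_2$ is elliptic for $X_2'$. We now swap the primed indices, so that $G_2$ is elliptic for $X_1'$ and $G_1$ for $X_2'$.

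We obtain a map $a_1':\Omega\to\Prob(\Ch X_1')$ which is $G_1'$-equivariant and $G_2\times G_2'$-invariant. Symmetrically, we obtain $a_1:\Omega\to\Prob(\Ch X_1)$ which is $G_1$-equivariant and $G_2\times G_j'$-invariant for some $j$. Define the measure on $\Omega/G_2$ as in Section 2.3. It is invariant under $G_1\times\GG'$, and $a_1(\omega)(o_1)$ is integrable for it because $\Omega/\GG$ has finite measure. If $j=1$, then
\[
c'\mapsto\int_{\Omega/G_2}a_1(\omega)(o_1)\,a_1'(\omega)(c')
\]
is a finite non-zero $G_1'$-invariant measure on $\Ch X_1'$, which is absurd. So $j=2$.

Restrict the measures on $\Omega/G_2$ and on $\Omega/G_2'$ to the $G_2\times G_2'$-invariant sets. The restrictions are $\sigma$-finite, thanks to $a_1$ and $a_1'$. They are equivalent and invariant, hence proportional by ergodicity. A point realization of this measure algebra, with the maps $a_1$ and $a_1'$, is the coupling $\Omega^{(1)}$. The other factor is treated in the same way.
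\end{proof}

\section{Volumes and rigidity}

In Sections 5.1 and 5.2, $\Omega$ is a free coupling of hyperbolic buildings $X$ and $X'$, of dimensions $n$ and $n'$.

\subsection{Chain maps}

We use the $\ell^2$-formalism of \cite{Ga}. Consider the von Neumann algebra of bounded random operators on the $\ell^2$-space of the chambers and panels of $X$ and $X'$. Applying $\E$ and $\E'$ to the diagonal entries defines a faithful finite normal trace, by mass transport. Here each panel is shared equally among its chambers. Let $\mathcal U$ be the $*$-algebra of affiliated operators \cite[Chapter 8]{Lu}.

A random integer matrix with finitely supported columns defines an element of $\mathcal U$. Indeed, keep only the columns of $\ell^1$-norm at most $k$. By mass transport the rows then have finite $\ell^1$-norm. Discard also the columns meeting a row of norm greater than $l$. What remains is bounded by Schur's test, and the diagonal projection onto the remaining columns has almost full trace for suitable $k$ and $l$. Restricting to such projections shows that products of matrices correspond to products in $\mathcal U$. It also shows that if the rows are finitely supported too, then the transpose corresponds to the adjoint.

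Call a random cellular chain map $C_*(\widehat X)\to C_*(\widehat X')$ \emph{admissible} if it preserves augmentations and equals $\kappa$ on cusps. In the opposite direction we use $\kappa^{-1}$. The complexes are acyclic, so admissible maps exist in both directions, and their compositions are chain homotopic to the identity through random homotopies.

\begin{lem}\label{chain}
We have $n=n'$. If $F$ and $F'$ are the degree $n$ parts of admissible maps from $X$ to $X'$ and from $X'$ to $X$, then in $\mathcal U$
\[
\Pi F^*=\Pi F^*\Pi',\qquad \Pi'=\Pi'F'^*\,\Pi F^* .
\]
\end{lem}

\begin{proof}
Suppose $n\ge n'$. There are no cells of dimension $n+1$, so $F'F-1=h\partial$ in degree $n$, for a random matrix $h$ with finite columns. Hence $F'F\Pi=\Pi\neq0$. In particular $F\ne0$ and $n=n'$. By symmetry $FF'\Pi'=\Pi'$. The chain map identity gives $\partial F\Pi=0$, that is $F\Pi=\Pi'F\Pi$. Likewise $F'\Pi'=\Pi F'\Pi'$, so $\Pi'=F\Pi F'\Pi'$. Now take adjoints.
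\end{proof}

\subsection{The volume inequality}

We write $dp$ for hyperbolic volume on the chambers of $X'$. For $p$ inside a chamber, the direction map $\widehat X'\setminus\{p\}\to S^{n-1}$ gives a winding number to every $(n-1)$-cycle avoiding $p$. For a point $p\in\Delta'$, let $p_{c'}$ be its copy in the chamber $c'$.

\begin{prop}\label{volume}
There is a random integer-valued function $D(c,p)$, for $c\in\Ch X$ and $p\in X'$, such that the cochains $\alpha^p_{c'}=D(\cdot,p_{c'})$ satisfy the following.
\begin{enumerate}
\item For almost every $p\in\Delta'$, they are finitely supported, and they are the rows of the degree $n$ part of an admissible chain map.
\item $\displaystyle\int_{\Delta'}\E'N(\alpha^p_{c'})\,dp\le\vol(\Delta)\,\E1$.
\end{enumerate}
\end{prop}

We first reduce this to two statements. We will construct a random map $f$ from the $(n-1)$-skeleton of $\widehat X$ to $\widehat X'$, equal to $\kappa$ on cusps, whose image has volume zero. It will be continuous on each cell when horoballs are taken as neighbourhoods of cusps. We let $D(c,p)$ be the winding number of $f(\partial c)$ around $p$, and we will prove:

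\begin{itemize}
\item[(a)] $\int_{X'}|D(c,p)|\,dp$ is bounded by a constant.
\item[(b)] For each $\varepsilon>0$ there is a random function $K(A,c,p)\ge0$ such that, almost everywhere,
\[
|\langle A,D(\cdot,p)\rangle|\le\sum_{c\in A}K(A,c,p),\qquad \int_{X'}K(A,c,p)\,dp\le(1+\varepsilon)\vol(\Delta).
\]
\end{itemize}

By (a) and mass transport, $\alpha^p_{c'}$ is finitely supported for almost every $p$. For almost every $p$, the map $f$ also avoids all the points $p_{c'}$. Retract their complement radially onto the $(n-1)$-skeleton, collapse small horoballs to their cusps, and take a random cellular approximation of the resulting map. This does not change the winding numbers around the $p_{c'}$, and it gives a chain map in degrees less than $n$. It sends $\partial c$ to the boundary of $\sum_{c'}D(c,p_{c'})c'$. This proves 1. Assertion 2 follows from (b) by applying mass transport to $\Psi(c,c')=\int_{c'}\int_{A\ni c}K(A,c,p)\,d\mu\,dp$.

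\begin{proof}[Proof of (a) and (b) for $n=2$]
Let $V$ be the vertex set of the barycentric subdivision of $X$. Choose a random map $u:V\to X'$, and extend it to $f$ by sending edges to geodesics. For $x\in V^3$, let $\theta_p(x)$ be the winding number around $p$ of the geodesic triangle with vertices $u(x)$. For almost every $p$ this is a cocycle on $V^3$. By Reshetnyak's majorization theorem \cite{AKP}, the triangle bounds a $1$-Lipschitz image of its comparison triangle in $\mathbb H^2$. Hence $\int|\theta_p(x)|\,dp\le\pi$, which gives (a).

By mass transport, for almost every $(\omega,p)$ and every $\rho$, only finitely many triples of diameter at most $\rho$ have $\theta_p\neq0$. Let $A$ be an oriented apartment. Two locally finite $2$-cycles with vertices in $V\cap A$, with simplices of bounded diameter, which both represent the fundamental class of $A$, differ by the boundary of a $3$-chain of the same kind. So $\theta_p$ has the same value on all of them, namely $\langle A,D(\cdot,p)\rangle$.

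Tile $A$ by equilateral triangles of angle $\pi/j$, and place the tiling according to the isometry-invariant probability measure. Moving each vertex to the barycenter of the chamber containing it gives a cycle as above. Let $K(A,c,p)$ be the expected sum of $|\theta_p|$ over the tiles whose center lies in $c$. The expected number of these tiles is $\vol(\Delta)/(\pi-3\pi/j)$. This gives (b) for large $j$.
\end{proof}

For $n\ge3$ we use barycenters, as in \cite{BCG,LS}. For $y\in X'$ put $B_y=\log\cosh d(\cdot,y)$. For a cusp $y$, let $B_y$ be its Busemann function. Normalize these functions to vanish at a base point. They are convex and $1$-Lipschitz. For $y\in X'$, the CAT$(-1)$ inequality gives $B_y''\ge\cosh^{-2}d(\cdot,y)$ along geodesics. Any chamber lies in an apartment with $y$, so inside a chamber
\[
\operatorname{Hess}B_y=I-\nabla B_y\otimes\nabla B_y .
\]

Let $C$ be a compact oriented Riemannian $n$-cell. Let $(J,\lambda)$ be a measure space, $y:J\to\widehat X'$ a measurable map, and $\psi$ a Lipschitz map from $C$ to the unit sphere of $L^2(J)$. Put $\nu_x=y_*(\psi_x^2\lambda)$ and $B_x=\int B_y\,d\nu_x(y)$. Assume that each $\nu_x$ either gives positive mass to $X'$ or is a Dirac mass. Let $\deg_p(\nu)$ be the degree of the vector field $x\mapsto-\nabla B_x(p)$ on $\partial C$.

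\begin{lem}\label{jacobian}
The degree is defined for almost every $p$, and
\[
\int_{X'}|\deg_p(\nu)|\,dp\le\int_C\Big(\frac{2\,\|d\psi_x\|_{HS}}{n-1}\Big)^n dx .
\]
\end{lem}

\begin{proof}
If $B_x$ has a minimum, then $\nu_x$ gives mass to $X'$, so $B_x$ is strongly convex on bounded sets and the minimum point $b(x)$ is unique. The function $B_x-B_{x'}$ is $2\|\psi_x-\psi_{x'}\|$-Lipschitz. Therefore $b$ is defined on an open subset of $C$ and is locally Lipschitz. The zeros of the vector field are the points of $b^{-1}(p)$. By the area formula, it suffices to bound the Jacobian of $b$ where $b(x)$ lies inside a chamber.

Put $v=\nabla B_y(b(x))$ and $Q=\int v\otimes v\,\psi_x^2\,d\lambda$, so that $\operatorname{tr}Q<1$. Differentiating $\int v\,\psi_x^2\,d\lambda=0$ gives
\[
(I-Q)\,db=-2L\circ d\psi,\qquad\text{where } L\chi=\int v\,\psi_x\,\chi\,d\lambda .
\]
We have $LL^*=Q$. The Cauchy-Binet formula and the inequality of the means give
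\[
|\operatorname{Jac}b|\le2^n\,\frac{\sqrt{\det Q}}{\det(I-Q)}\Big(\frac{\|d\psi\|_{HS}^2}{n}\Big)^{n/2}.
\]
For $n\ge3$ and $Q\ge0$ of trace at most $1$, we have $\sqrt{\det Q}/\det(I-Q)\le(\sqrt n/(n-1))^n$ by \cite[Appendice B]{BCG}.
\end{proof}

\begin{proof}[Proof of (a) and (b) for $n\ge3$]
Let $V$ be the set of chambers and cusps of $X$. Choose a $G$-equivariant Lipschitz map $\psi$ from $X$ to the unit sphere of $\ell^2(V)$ with the following properties: it involves finitely many indices on each chamber, it involves at most one cusp at each point, and it equals the basis vector $\xi$ on a horoball at each cusp $\xi$. A normalized partition of unity will do. Choose a random map $u:V\to\widehat X'$ sending chambers into $X'$ and equal to $\kappa$ on cusps. Put $\nu_x=\sum_v\psi_x(v)^2\delta_{u(v)}$.

If $\nu_x$ gives mass less than $1/2$ to cusps, then $B_x$ is proper, and we set $f(x)=b(x)$. Otherwise $B_x$ is strictly decreasing along every ray to the cusp charged by $\nu_x$, and we let $f(x)$ be this cusp. As the mass tends to $1/2$, the point $b(x)$ leaves every compact set. It stays within bounded distance of a ray to the cusp, because neighbourhoods of that ray are convex. So $f$ is continuous. It is locally Lipschitz where it takes values in $X'$, so the image of the $(n-1)$-skeleton has volume zero.

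For $p\ne f(x)$, the vector $-\nabla B_x(p)$ makes an acute angle with the direction of $f(x)$, by convexity. Hence $D(c,p)=\deg_p(\nu|_c)$. In this equality and below, we truncate the chambers deep in the cusps. The measures considered then give mass greater than $1/2$ to a cusp on the parts removed, so the vector fields have no zeros there. Lemma \ref{jacobian} now gives (a).

Let $s>n-1$. For an apartment $A$ and $x\in A$, define a unit vector of $L^2(A\times V)$ by
\[
\psi^A_x(z,v)=C_s\,e^{-s\,d(x,z)/2}\,\psi_z(v),
\]
where $C_s$ is a normalizing constant. Let $\nu_x^A$ be the corresponding measure on $\widehat X'$, with $y(z,v)=u(v)$. Its mass at $\kappa(\xi)$ tends to $1$ as $x$ goes deep into the cusp $\xi$. We have $\|d\psi^A\|_{HS}=s/2$. So $K(A,c,p)=|\deg_p(\nu^A|_c)|$ satisfies
\[
\int K(A,c,p)\,dp\le\Big(\frac{s}{n-1}\Big)^n\vol(\Delta).
\]

Join the two families by $(\cos t\,\psi_x,\ \sin t\,\psi_x^A)$, for $0\le t\le\pi/2$. For a panel $P$ of $A$, let $h(A,P,p)$ be the degree of this family on $P\times[0,\pi/2]$. By Lemma \ref{jacobian}, $\int|h(A,P,p)|\,dp$ is bounded by a constant. By mass transport, for almost every $(\omega,A,p)$ only finitely many $P$ have non-zero degree. Considering the boundary of $c\times[0,\pi/2]$, we get, with a sign independent of $c$,
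\[
D(c,p)-\deg_p(\nu^A|_c)=\pm\sum_{P\ni c}h(A,P,p).
\]
Multiply by $A(c)$ and sum over $c$. The right hand sides cancel, since $A$ is a cycle. This gives (b) for $s$ close to $n-1$, and completes the proof of Proposition \ref{volume}.
\end{proof}

\subsection{Application to measure equivalence of Kac-Moody lattices}

\begin{thm}\label{rigid}
Every coupling of hyperbolic buildings $X$ and $X'$ admits a random isomorphism $X\to X'$.
\end{thm}

\begin{proof}
Suppose first that the coupling is free. Take $p$ and $F$ as in assertion 1 of Proposition \ref{volume}, so that $F^*c'=\alpha^p_{c'}$. Let $Z$ be the diagonal projection onto the chambers $c'$ with $\Pi\alpha^p_{c'}=0$. Then $\Pi F^*Z=0$, so $\Pi'Z=0$ by Lemma \ref{chain}. As $\Pi'c'\ne0$ for all $c'$, we get $Z=0$. Propositions \ref{minimal} and \ref{volume} now give
\[
\vol(\Delta')\,\E'1\le\int_{\Delta'}\E'N(\alpha^p_{c'})\,dp\le\vol(\Delta)\,\E1 .
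\]
By symmetry these are equalities. So we can fix $p$ such that almost surely $N(\alpha^p_{c'})=1$ for all $c'$. By Proposition \ref{minimal} there is a random map $\phi:\Ch X'\to\Ch X$ such that $\Pi F^*=\Pi U$, where $Uc'=\pm\phi(c')$. In the opposite direction we obtain $F'$, $\phi'$ and $U'$.

Lemma \ref{chain}, used in both directions, gives
\[
\Pi'=\Pi'F'^*\Pi U=\Pi'F'^*U=\Pi'U'U .
\]
So $\phi'\phi=\mathrm{id}$, and likewise $\phi\phi'=\mathrm{id}$. The projection $\Pi'$ kills the indicator function of each panel $P'$, and $\Pi U=\Pi U\Pi'$. Hence $\sum_{c'\in P'}\pm\Pi\phi(c')=0$. Lemma \ref{relations} gives $q'\ge q$, and by symmetry $q'=q$. The same lemma then shows that $\phi$ and $\phi'$ map panels to panels. By Lemma \ref{panels}, $\phi'$ is an isomorphism.

In general we obtain a random isomorphism $\Theta$ on a free coupling $\Omega\times\Omega_0$, where $\Omega_0$ is a probability space. The law of $\Theta(\omega,z_1)^{-1}\Theta(\omega,z_2)$ on $(\Omega\times\Omega_0\times\Omega_0)/G'$ is a finite measure on $\Aut(X)$, invariant under conjugation by $G$. By Lemma \ref{icc}, $\Theta$ depends only on $\omega$.
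\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\GG=G\times G$ and $\mathcal G=\Aut(X\times X)$. The group $\mathcal G$ is unimodular, since a subgroup of finite index is generated by compact subgroups. It contains $\GG$ cocompactly. So $\mathcal G/\GG$ has a finite invariant measure, and $\Lambda$ is a lattice in $\mathcal G$. This proves the ``if'' parts of both assertions.

By Proposition \ref{products} and Theorem \ref{rigid}, every ergodic measure equivalence coupling of $G\times G$ and $G'\times G'$ admits a random isomorphism $X\times X\to X'\times X'$ that maps factors to factors. This proves 2. Together with Lemma \ref{icc}, it also verifies the hypotheses of Theorem \ref{furman} for $\GG<\mathcal G$. So a countable group measure equivalent to $\Lambda$ maps with finite kernel onto a discrete subgroup $\Gamma<\mathcal G$, and $\mathcal G/\Gamma$ has a $\GG$-invariant probability measure. Averaging this measure over $\mathcal G/\GG$ shows that $\Gamma$ is a lattice.
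\end{proof}

\begin{rem}
With a single factor, the same proof shows that the countable groups measure equivalent to $G$ are, up to finite kernels, the lattices in $\Aut(X)$. This applies to some Gromov hyperbolic groups. Let $\Delta$ be a right-angled $r$-gon with $r\ge5$, and let $q\ge r-2$ be a prime power, so that $W(1/q)<\infty$. Then $X$ is a Bourdon building \cite{Bo}. The graph product of $r$ cyclic groups of order $q+1$ over an $r$-cycle is a cocompact lattice in $\Aut(X)$, so its measure equivalence class is determined as well.
\end{rem}

\section{Arbitrary 2-spherical types}

We now prove Theorem \ref{general}. Let $Z$ be the product of the Davis complexes of the two buildings of $\Lambda$. It is a proper CAT$(0)$ space \cite{Da}. Its spaces of directions are compact and have finitely many isometry types. So for each $\eta>0$ they all have $\eta$-nets of size at most some $M(\eta)$.

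Let $Y$ be the product of the two buildings of a 2-spherical Kac-Moody lattice over $\mathbb F_k$. It is a 2-spherical building of thickness $k+1$. We now let $r$ denote its rank, and number its types from $1$ to $r$. Suppose that the two lattices are measure equivalent. Take a free ergodic coupling of $Y$ with the product of the buildings of $\Lambda$, by passing to an ergodic component of a free one. Normalize the functional $\E$ on $\Ch Y$ to have mass $1$, and let $\|\cdot\|$ be the corresponding $L^2$-norm.

We will show that, for $k$ large in terms of $r$ and $M$, there is a random map $\Ch Y\to Z$ which is constant on $\Ch Y$. This is an invariant section of $Z$. Replacing a point by the uniform measure on the chambers containing it, we contradict \eqref{compact}. Theorem \ref{general} then follows, using Theorem \ref{KM} for its last assertion.

\subsection{Contraction}

For a random map $f:\Ch Y\to Z$, let $E_sf(x)$ be the barycenter of $f$ over the $s$-panel of $x$. The operator $E_s$ is the nearest point projection, in $L^2$, onto the maps constant on $s$-panels, and it is $1$-Lipschitz. Put
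\[
\cE_s(f)=\|d(f,E_sf)\|,\qquad \cE=\max_s\cE_s,\qquad T=E_1\cdots E_r .
\]
The same definitions apply to real functions. Let $E_{su}$ be the barycenter over residues of type $\{s,u\}$. These residues are generalized $m$-gons of order $k$, with $m\in\{2,3,4,6\}$. By the eigenvalue computation of \cite{FH}, on real functions we have $\|E_uE_s-E_{su}\|\le2/\sqrt k$ on each residue.

\begin{lem}\label{contraction}
Let $\varepsilon>0$. For $k$ large in terms of $\varepsilon$, $r$ and $M$, we have $\cE(Tf)\le\varepsilon\cE(f)$ and $\|d(f,Tf)\|\le2r\cE(f)$.
\end{lem}

\begin{proof}
Let $s\ne u$, and put $h=E_sf$ and $b=E_{su}h$. Work in one residue $R$ of type $\{s,u\}$, on which $b$ is constant. For a direction $\xi$ at $b$, put
\[
g_\xi(x)=d(b,h(x))\cos\angle_b(\xi,h(x)).
\]
The first variation formula gives $\avg_Rg_\xi\le0$. Let $P\subset R$ be a $u$-panel, $b_P$ the barycenter of $h$ over $P$, and $\xi$ the direction of $b_P$ at $b$. The CAT$(0)$ law of cosines and the variance inequality give
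\begin{align*}
\avg_Pd(b_P,h)^2&\ge\avg_Pd(b,h)^2+d(b,b_P)^2-2d(b,b_P)\avg_Pg_\xi,\\
\avg_Pd(b,h)^2&\ge\avg_Pd(b_P,h)^2+d(b,b_P)^2 .
\end{align*}
Hence $d(b,b_P)\le\avg_Pg_\xi$ if $b_P\ne b$. Replace $\xi$ by a nearest point in an $\eta$-net, and apply the spectral bound to the at most $M(\eta)$ resulting functions. In $L^2(R)$ we obtain
\[
\|d(E_uh,b)\|\le\gamma\|d(h,b)\|,\qquad \gamma=\eta+2\sqrt{M(\eta)/k}.
\]
We can make $\gamma\le1/2$ as small as we wish. Integrating over the residues, we get $\|d(h,b)\|\le2\cE_u(h)\le4\cE(f)$. As $b$ is constant on $s$-panels,
\[
\cE_s(E_uf)\le\|d(E_uf,E_uh)\|+\|d(E_uh,b)\|\le\cE_s(f)+4\gamma\cE(f).
\]
Also $\cE_u(E_uf)=0$. Applying the $r$ operators in turn gives $\cE(Tf)\le4\gamma r(1+4\gamma)^r\cE(f)$. Each of them moves the map by at most $(1+4\gamma)^r\cE(f)$.
\end{proof}

So if $\cE(f)<\infty$, the maps $T^jf$ converge to a map that is constant on all panels, hence on $\Ch Y$. It remains to find one such $f$.

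We first record the case of real functions. There the limit is $\E f$, by ergodicity, and so $\|Tf-\E f\|\le4r\varepsilon\|f\|$ for $\varepsilon\le1/2$. The linear operators $E_s$ are idempotent and commute up to an error $4/\sqrt k$. It follows that, given $\varepsilon$ and $L$, for $k$ large in terms of $\varepsilon$, $L$ and $r$,
\begin{equation}\label{mixing}
\|wf-\E f\|\le\varepsilon\|f\|
\end{equation}
for every word $w$ of length at most $L$ in the $E_s$ that involves all of them.

\subsection{Integrability}

\begin{lem}
For $k$ large in terms of $r$, there is a random map $f:\Ch Y\to Z$ with $\cE(f)<\infty$.
\end{lem}

\begin{proof}
In this proof $E_s$ denotes linear averaging, of functions or of measures, and $P_s(x)$ is the $s$-panel of $x$. For a random map $\nu:\Ch Y\to\Prob(Z)$ put
\[
\rho_t(x,y)=(\nu_x\otimes\nu_y)\{d>t\},\qquad\beta_t^\nu(x)=\sum_s\avg_{y\in P_s(x)}\rho_t(x,y).
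\]
We have $\rho_{t+t'}(x,z)\le\rho_t(x,y)+\rho_{t'}(y,z)$.

\emph{Step 1: averaging.} Let $s\ne u$, and let $R$ be the $\{s,u\}$-residue of $x$, a generalized $m$-gon. Consider the random walk from $x$ that makes $m$ uniform steps, alternately in $s$-panels and $u$-panels. It reaches each chamber of $R$ with probability at least $(k+1)^{-m}\ge2^{-6}/|R|$. Hence the function $g(x)=\avg_{z\in R}\rho_{6t}(x,z)$ satisfies
\[
g\le2^6\sum_{i<m}w_i\beta_t^\nu,
\]
where $w_i$ is the alternating word of length $i$ in $E_s$ and $E_u$. Passing through a uniform point of $R$, we see that the $s$-term of $\beta_{12t}^{E_u\nu}$ is at most $E_ug+E_sE_ug$. The $u$-term is at most $E_u\beta_t^\nu$. Thus $\beta_{12t}^{E_u\nu}$ is bounded by a sum of words applied to $\beta_t^\nu$, and each of these words involves $E_u$.

Now let $f:\Ch Y\to Z$ be a random map, viewed as a family of Dirac masses. Put $\beta=\beta^f_t$, $b=\E\beta$ and $C=12^r$. Put $\nu=E_1\cdots E_r\delta_f$ and $\beta^*=\beta^\nu_{Ct}$. By iteration, $\beta^*$ is bounded by a sum of at most $L$ words applied to $\beta$. Each has length at most $L$ and involves all the $E_s$, and $L$ depends only on $r$. Since $\beta\le r$, \eqref{mixing} gives
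\begin{equation}\label{gain}
\|\beta^*\|\le L\big(b+\varepsilon\sqrt{rb}\,\big).
\end{equation}

\emph{Step 2: correction.} Let $K_x$ be the set of $z\in Z$ such that the closed ball of radius $Ct$ around $z$ has $\nu_x$-mass at least $9/10$. It has diameter at most $2Ct$. Put $f'(x)=f(x)$ if $f(x)\in K_x$ or $K_x=\emptyset$. Otherwise let $f'(x)$ be the circumcenter of $K_x$. The measure $\nu_x$ is the law of $f$ at the end of a walk of $r$ steps from $x$. The probability that one of these steps moves $f$ by more than $t$ has mean at most $b$. So $f'\ne f$ with probability at most $10b$.

Call $x$ good if $\beta^*(x)\le1/100$. In that case $K_x\ne\emptyset$. If $x$ and $y$ are adjacent and good, then passing through a suitable chamber of their panel gives $\rho_{2Ct}(x,y)\le1/50$. It follows that points of $K_x$ and $K_y$ are within $4Ct$ of each other, and that $d(f'(x),f'(y))\le8Ct$. By Chebyshev's inequality and \eqref{gain},
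\[
\E\beta^{f'}_{8Ct}\le2r\cdot10^4\,\|\beta^*\|^2\le C'(b+\varepsilon^2)\,b,
\]
where $C'$ depends only on $r$.

\emph{Step 3: iteration.} Choose $\varepsilon$ and $b_0$ with $C'(b_0+\varepsilon^2)\le(8C)^{-3}$. Start with any random map $f_0$, and take $t_0$ so large that $\E\beta^{f_0}_{t_0}\le b_0$. Step 2 produces maps $f_j$ with
\[
\E\beta^{f_j}_{t_j}\le b_j,\qquad t_j=(8C)^jt_0,\qquad b_j=(8C)^{-3j}b_0 .
\]
At each chamber they are almost surely eventually constant. Their limit $f$ differs from $f_j$ with probability at most $20b_j$. Hence, for $y$ uniform in a panel of $x$, we have $d(f(x),f(y))>t_j$ with probability at most $41b_j$. As $\sum_jt_{j+1}^2b_j<\infty$, we conclude that $\cE(f)<\infty$.
\end{proof}

This completes the proof of Theorem \ref{general}.

\begin{rem}
Section 3 applies to every Kac-Moody lattice, whatever its Weyl group. Hyperbolic type is used in Sections 4 and 5, above all for the sharp constant in Proposition \ref{volume}. Some restriction in Theorem \ref{main} is necessary: Kac-Moody lattices of rank $2$ act on products of two trees, and they are all measure equivalent. For 2-spherical Weyl groups that are not of hyperbolic type, the exact classification is not settled here.
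\end{rem}

\end{document}
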